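\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\BH}{\mathbb H}
\newcommand{\BS}{\mathbb S}
\newcommand{\BZ}{\mathbb Z}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title[An elementary finiteness theorem]{An elementary proof of a finiteness theorem for hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Biringer and Souto showed that an upper bound on the rank of the fundamental group, together with lower bounds on the injectivity radius and the spectral gap, leaves only finitely many closed hyperbolic 3-manifolds. We give a direct proof that uses neither tameness nor geometric limits. It shows that the Cheeger constant times the volume is at most $8\pi(\rank+4)$.
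\end{abstract}

\maketitle

\section{Introduction}

Bounds on the geometry of a closed hyperbolic 3-manifold often determine it up to finitely many possibilities. The basic example is that only finitely many have volume at most $V$ and injectivity radius at least $\epsilon$ \cite[Theorem E.2.4]{BP}. Biringer and Souto \cite{BS} discovered that the volume bound can be traded for bounds on the first eigenvalue $\lambda_1$ of the Laplacian and on the \emph{rank} of the fundamental group, the least size of a generating set.

\begin{thm}[Biringer--Souto]\label{main}
Fix $\epsilon,\delta,k>0$. Up to isometry, only finitely many closed hyperbolic 3-manifolds $M$ satisfy $\inj(M)\ge\epsilon$, $\lambda_1(M)\ge\delta$ and $\rank(\pi_1M)\le k$.
\end{thm}

Their proof extracts, from a sequence of counterexamples, a geometric limit with a degenerate end. It relies on chains of carrier graphs, the Tameness Theorem \cite{Agol,CG}, Marden's stability theorem, and Canary's covering and filling theorems \cite{Canary}. Their later structure theorem \cite{BS2} builds on the same tools. Our aim is to do without all of these. Using convex sets, double covers and the Gauss--Bonnet formula, we prove the following bound on the Cheeger constant $h(M)$, from which Theorem \ref{main} follows in three lines.

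\begin{thm}\label{linear}
Every closed hyperbolic 3-manifold $M$ satisfies
$$h(M)\vol(M)\le 8\pi\big(\rank(\pi_1M)+4\big).$$
\end{thm}

Here is the idea. Let $n=\rank(\pi_1M)+4$. If the inequality fails, no subset with half the volume of $M$ has perimeter at most $4\pi n$. So a set that grows gradually, keeping within this perimeter, can never fill $M$. We make one that does. The convex hull of an orbit of $\pi_1M$ is all of $\BH^3$, and we add it one tetrahedron at a time, each costing at most $4\pi$ in perimeter. After each addition we win the cost back. First we fill in the dents of our set, which does not increase its perimeter. Then we climb a tower of double covers until the first Betti number is at most $n$. At the top the boundary is saddle-shaped, so Gauss--Bonnet bounds its area by $4\pi(n-1)$.

Several ingredients are borrowed. Filling in dents is Shefel's construction of the two-convex hull; see \cite[Chapter 4]{AKP}. The closest earlier argument is Choi's approach to tameness \cite{Choi}, which makes a submanifold two-convex, passes to a cover, and bounds the area of the boundary of a convex hull there. Choi attributes this use of covers to Agol and Freedman, and it also appears in \cite{CG}. Our condition of having no peaks resembles the balanced polyhedra of \cite{Bowditch}. The tower is that of Papakyriakopoulos, in the form given by Shapiro and Whitehead \cite{SW}. We count curvature by critical points, as in \cite{Banchoff}, and extend it additively from convex sets, as in \cite{Schneider}. Finally, Lackenby \cite{Lackenby} proved the analogue of Theorem \ref{linear} for Heegaard genus, by sweeping out $M$ with surfaces of bounded area.

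In Section \ref{persec} we recall some facts about perimeter and deduce Theorem \ref{main} from Theorem \ref{linear}. Section \ref{domsec} introduces the sets we work with, Section \ref{gbsec} contains the Gauss--Bonnet estimate, and Section \ref{fillsec} explains how to fill dents. Theorem \ref{linear} is proved in Section \ref{proofsec}, and the last section records two corollaries.

\section{Perimeter and the Laplacian}\label{persec}

Throughout, $M=\BH^3/\Gamma$ is closed, but not necessarily orientable, and $p:\BH^3\to M$ is the projection. We use the Klein model, in which hyperbolic and Euclidean convexity agree. A \emph{height function} is a nonconstant affine function on $\BH^3$. Words like `above' and `horizontal' refer to the height function at hand.

For a compact convex set $C\subset\BH^3$, let $S(C)$ be its surface area, with both sides counted if $C$ is planar. By Crofton's formula \cite{Santalo}, $S(C)$ is a fixed multiple of the measure of the set of geodesics meeting $C$. So $S$ is monotone, and continuous along decreasing sequences.

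We write $\Per(E)$ for the perimeter of a measurable set $E$, that is, the total variation of its indicator function, and $\Fr E$ for its frontier. We need the following standard properties \cite[Chapter 3]{AFP}.
\begin{enumerate}
\item[(P1)] $\Per(E)\le\area(\Fr E)$, and $\Per(E\cup F)\le\Per(E)+\Per(F)$.
\item[(P2)] If $E_1\subset E_2\subset\cdots\subset M$, then $\Per(\bigcup E_i)\le\liminf\Per(E_i)$.
\item[(P3)] Intersecting a bounded subset of $\BH^3$ with a half-space does not increase its perimeter.
\end{enumerate}
For (P3), apply the divergence theorem on the part removed to the gradient of the distance from the half-space, a unit vector field with nonnegative divergence.

The \emph{Cheeger constant} of $M$ is
$$h(M)=\inf_{E\subset M}\frac{\Per(E)}{\min\{\vol(E),\vol(M\setminus E)\}}.$$
By approximation, the infimum is unchanged if only smooth sets are allowed. Buser's inequality \cite{Buser} states that
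\begin{equation}\label{buser}
\lambda_1(M)\le4h(M)+10h(M)^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}, given Theorem \ref{linear}]
By \eqref{buser} we have $h(M)\ge\min\{1,\delta/14\}$, so $\vol(M)\le8\pi(k+4)\max\{1,14/\delta\}$. Since $\inj(M)\ge\epsilon$, the finiteness result quoted at the start of the paper applies.
\end{proof}

\section{Domains, pits and peaks}\label{domsec}

All our triangulations have geodesic simplices. Any triangulation of $M$ can be subdivided so that finitely many given convex polytopes in $\BH^3$ become subcomplexes of its lift. When convenient, we identify a simplex of $M$ with one of its lifts.

Let $f:N\to M$ be a local homeomorphism from a 3-manifold without boundary. A \emph{lift} to $N$ of a set $A\subset\BH^3$ is a continuous map $g:A\to N$ with $f\circ g=p$, and lifts of paths are defined similarly. Two lifts of a connected set that agree at one point are equal.

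\begin{defi}
We call $N$ a \emph{domain} if $M$ has a triangulation with the following property. For each closed simplex $\sigma$, the set $f^{-1}(\sigma)$ is a disjoint union of finitely many relatively open \emph{sheets}, each mapped homeomorphically onto a set $\sigma\setminus C$, where $C\subset\sigma$ is compact, convex and possibly empty.
\end{defi}

Sheets need not be connected, and they restrict to sheets over any subdivision. A \emph{subdomain} of $N$ is an open subset that, after subdividing, meets each sheet in a set of the same form $\sigma\setminus C'$. Note that $M$ is itself a domain. Since intersections of convex sets are convex, the image $f(N)$ of a domain is a subdomain of $M$, and so is the union of two subdomains of $M$.

\begin{lem}\label{domains}
Let $N$ be a domain.
\begin{enumerate}
\item If $g$ is a lift to $N$ of a finite union $\Omega$ of bounded open convex polytopes, then $g(\Omega)$ is a subdomain.
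\item Every finite cover of $N$ is a domain.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), subdivide so that $\Omega$ is a union of open simplices. The open set $g(\Omega)$ then meets each sheet in the complement of a subcomplex of $\sigma$. After a barycentric subdivision, each simplex meets this subcomplex in a single face or not at all.

For (2), let $C$ be compact and convex. We claim that any convex polytope $P$ is a finite union of simplices $\tau$ for which $\tau\setminus C$ is empty or contractible. This is clear if $P$ is a point or misses $C$. Otherwise choose $c\in P\cap C$, decompose by induction the facets of $P$ not containing $c$, and cone from $c$. The complement of $C$ in the cone over $\tau$ deformation retracts radially to $\tau\setminus C$, so the claim follows. Now apply the claim to every sheet and pass to a common subdivision. Any cover of $N$ is trivial over each new sheet.
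\end{proof}

\begin{defi}
A domain $N$ \emph{has no pits} if, whenever $B^+\subset\BH^3$ is a closed half-ball with center $y$, every lift of $B^+\setminus\{y\}$ to $N$ extends over $y$.

It \emph{has no peaks} if, whenever $z\in N$ and $H\subset\BH^3$ is a closed half-space containing a point $y$ with $p(y)=f(z)$, some unbounded path in $H$ starting at $y$ lifts to a path in $N$ starting at $z$.
\end{defi}

For example, a small open simplex in $M$ has peaks, and the complement of a small closed simplex has pits. Since half-balls are simply connected, a finite cover of a domain without pits has no pits.

\section{The area of a saddle-shaped boundary}\label{gbsec}

All homology and cohomology below has coefficients in $\BZ/2$, and $b_i$ denotes the corresponding Betti number.

\begin{prop}\label{area}
Let $f:N\to M$ be a connected domain with no pits and no peaks. If $f(N)\ne M$, then $\Per(f(N))\le4\pi(b_1(N)-1)$.
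\end{prop}

If $N$ were the interior of a compact manifold with smooth boundary, that boundary would have curvature at most $-1$, and this would be the usual Gauss--Bonnet estimate. As domains are rougher, we apply Gauss--Bonnet to the convex sets that define them and add up the results.

Each $\xi\in\BS^2$ gives a height function $y\mapsto\xi\cdot y$. A nonempty compact convex set $C$ has a unique highest point $y_\xi(C)$ for almost every $\xi$.

\begin{lem}\label{gb}
There is a continuous function $w\ge0$ on $\BH^3\times\BS^2$, with compact support, such that every nonempty compact convex $C\subset\BH^3$ satisfies
$$1+\frac{S(C)}{4\pi}=\sum_{\gamma\in\Gamma}\int_{\BS^2}w\big(y_\xi(\gamma C),\xi\big)\,d\xi.$$
\end{lem}

\begin{proof}
Sending $\xi$ to the upward hyperbolic unit normal of the horizontal plane through $y$ defines a diffeomorphism $\BS^2\to T^1_y\BH^3$. Let $J(y,\xi)>0$ be its Jacobian. Choose a continuous $\varphi\ge0$ on $\BH^3$, with compact support, such that $\sum_\gamma\varphi(\gamma y)=1$ for all $y$. Set $w=\varphi J/4\pi$.

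Suppose that $C$ is a 3-dimensional polytope and $y$ is a vertex. The integral of $J(y,\cdot)$ over $\{\xi:y_\xi(C)=y\}$ is the exterior solid angle at $y$, which equals the angle defect of $\partial C$ there. Isometries preserve these defects, so the right-hand side is their sum divided by $4\pi$. By Gauss--Bonnet on $\partial C$, that sum is $4\pi+S(C)$. In general, $C$ is a decreasing intersection of such polytopes, and both sides pass to the limit, the right one by dominated convergence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{area}]
We first express $N$ as a signed sum of convex sets. For each sheet $\sigma\setminus C$, over simplices of all dimensions, list $\sigma$ with the sign $(-1)^{3-\dim\sigma}$ and, if it is nonempty, $C$ with the opposite sign. Call the listed sets $C_j$ and their signs $n_j$, and regard the $C_j$ as subsets of $\BH^3$.

Let $\chi_c$ be the Euler characteristic of compactly supported \v Cech cohomology. It is additive when a space is split into a closed set and its complement, and equals $1$ on nonempty compact convex sets. At each point of $M$, the signs $(-1)^{3-\dim\sigma}$ of the simplices containing that point add up to $1$. Additivity therefore gives
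\begin{equation}\label{chi}
\chi_c(N)=\sum_jn_j,\qquad
\chi_c\big(f^{-1}p(A)\big)=\sum_{(j,\gamma)\,:\,\gamma C_j\cap A\ne\emptyset}n_j
\end{equation}
for any compact convex $A\subset\BH^3$ on which $p$ is injective.

Only tetrahedra and triangles contribute to $\sum n_jS(C_j)$. The triangles contribute minus twice the area of the preimage of the 2-skeleton, which is minus the sum of $\area(\partial\sigma\setminus C)$ over all sheets over tetrahedra. Hence, summing on the right over those sheets,
$$-\sum_jn_jS(C_j)=\sum\big(S(C)-\area(C\cap\partial\sigma)\big).$$
Whether $C$ is solid or planar, its term bounds the area of the frontier of $C$ in $\sigma$. These frontiers cover $\Fr f(N)$, so the sum is at least $\Per(f(N))$. Together with \eqref{chi} and Lemma \ref{gb}, this gives
$$\chi_c(N)-\frac{\Per(f(N))}{4\pi}\ \ge\ \sum_jn_j\Big(1+\frac{S(C_j)}{4\pi}\Big)=\int_{\BS^2}\sum_yw(y,\xi)\,i(y,\xi)\,d\xi,$$
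where $i(y,\xi)$ is the sum of $n_j$ over the pairs $(j,\gamma)$ with $y_\xi(\gamma C_j)=y$. Since $f(N)\ne M$, the manifold $N$ is not compact, so Poincar\'e duality gives $\chi_c(N)=-b_2+b_1-1\le b_1-1$. It remains to show that $i(y,\xi)\ge0$ for almost every $\xi$ and all $y$.

Fix $\xi$ such that all lifted simplices and all sets $\gamma C_j$ have unique highest points, and fix $y$. Let $B$ be a closed ball about $y$ that embeds in $M$ and meets only those of these sets that contain $y$. Let $D$ be a horizontal slice of $B$ just above $y$, so close to $y$ that it meets each of these sets that contains both $y$ and a higher point. Then $y$ is the highest point of $\gamma C_j$ exactly when $\gamma C_j$ contains $y$ and misses $D$. So by \eqref{chi},
$$i(y,\xi)=\#f^{-1}p(y)-\chi_c(F),\qquad\text{where }F=f^{-1}p(D).$$
Now $F$ is a surface with boundary, and $\chi_c(F)\le\dim H^0_c(F)+\dim H^2_c(F)$. The first term counts its compact components, and the second counts its components with empty boundary. The following two claims therefore finish the proof.

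\smallskip
\emph{The surface $F$ has at most $\#f^{-1}p(y)$ compact components.} Such a component covers $D$, so it is the image of a lift $g$ of $D$. Let $B^+$ be the upper half of $B$. If a simplex $\sigma$ meets $D$, then $g(\sigma\cap D)$ lies in a sheet $\sigma\setminus C$ for which $C$ misses $D$. Thus $C\cap B^+\subset\{y\}$, and $g$ extends over the connected set $(\sigma\cap B^+)\setminus\{y\}$. If $\sigma$ misses $D$, this set is empty. By uniqueness of lifts, the extensions agree on common faces and define a lift of $B^+\setminus\{y\}$. As $N$ has no pits, this lift extends over $y$. Different components give different values at $y$.

\smallskip
\emph{Every component of $F$ has nonempty boundary.} Let $z\in F$, and let $\Lambda$ be the cone from $y$ over $D$. As $N$ has no peaks, some path in $N$ starting at $z$ lifts an unbounded path that starts in $D$ and never rises above $D$. Stop the latter when it first meets the side of $\Lambda$, having perturbed it to avoid $y$. Now push it radially away from $y$ onto $D$. This homotopy lifts to $N$. Indeed, each point of the lifted path lies in a sheet $\sigma\setminus C$ where $C$ either misses $B$ or contains $y$, and in both cases a point of $B$ that moves away from $y$ cannot enter $C$. We obtain a path in $F$ from $z$ to $\partial F$.
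\end{proof}

\section{Filling pits}\label{fillsec}

We now show that pits can be removed without increasing perimeter and without creating new loops.

\begin{prop}\label{hull}
Let $Z$ be a subdomain of a domain $N$ without pits.
\begin{enumerate}
\item If $Z$ is connected and has no peaks, it lies in a connected subdomain $V$ with no pits and no peaks such that $\pi_1Z\to\pi_1V$ is surjective.
\item Suppose that $N=M$ and that no subset of $M$ with volume $v$ has perimeter at most $a$. If $\vol(Z)<v$ and $\Per(Z)\le a$, then $Z$ lies in a subdomain $V$ with no pits and with $\vol(V)<v$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix sheets for which $Z$ is a subdomain, and consider the open sets $V\supset Z$ that are subdomains for the same sheets. In case (1), require that $V$ be connected, have no peaks, and that $\pi_1Z\to\pi_1V$ be onto. In case (2), require that $\vol(V)<v$ and $\Per(V)\le a$. These conditions pass to increasing unions; in case (2) this uses (P2) and the hypothesis on $v$. By Zorn's lemma there is a maximal such $V$. We claim it has no pits.

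If it does, a lift of some punctured half-ball to $V$ extends in $N$, but not in $V$, over its center $y$. Identify a small closed ball $B$ about $y$ with its lift to $N$, choosing $B$ to meet only simplices that contain $y$. There is then a height function $\ell$ with $\ell(y)=0$ that is negative at every other point of the compact set $B\setminus V$. So for small $t>0$, the spherical cap $\partial B\cap\{\ell\ge-t\}$ lies in $V$. Set
$$R=\inte B\cap\{\ell>-t\},\qquad V'=V\cup R.$$
Since $y\in V'\setminus V$, it suffices to show that $V'$ meets all our requirements.

A sheet meeting $R$ intersects $V$ in a set $\sigma\setminus C$ with $y\in C$. The convex set $C\cap\{\ell>-t\}$ contains $y$ and misses $\partial B$, so it lies in $R$. Thus $C\setminus R=C\cap\{\ell\le-t\}$ is compact and convex, and $V'$ is a subdomain for the same sheets.

In case (1), suppose that a half-space contains a point $z\in R$. It then contains one of any two opposite horizontal segments from $z$ to $\partial B$. This segment runs through $R$ and ends in $V$, so $V'$ has no peaks. Next, as $V$ has no peaks, any $z\in V\cap R$ can be joined to $\partial B$ by a path in $V\cap B$ that never descends below $z$. The spherical cap is connected, so $V\cap B\cap\{\ell>-t\}$ is connected, and hence so is its interior $V\cap R$. Since $R$ is convex, $V'$ is connected and $\pi_1V\to\pi_1V'$ is onto by van Kampen's theorem.

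In case (2), the set $B\setminus V'$ is the intersection of $B\setminus V$ with the half-space $\{\ell\le-t\}$, and the two sets differ only within a compact subset of $\inte B$. So (P3) gives $\Per(V')\le\Per(V)$. Also $\vol(V')<v$ if $B$ was chosen small enough.
\end{proof}

\section{Growing sets in manifolds with bounded rank}\label{proofsec}

Let $n=\rank(\Gamma)+4$ and fix $x\in\BH^3$. As $M$ is closed, every half-space meets the orbit $\Gamma x$, and hence $\conv(\Gamma x)=\BH^3$. By adding four elements to a smallest generating set, we obtain generators $s_1,\dots,s_n$ of $\Gamma$ such that $x$ is interior to $\conv\{s_1x,\dots,s_nx\}$. Choose also a walk $1=\gamma_0,\gamma_1,\dots,\gamma_m$ in the Cayley graph for these generators such that $\conv\{\gamma_0x,\dots,\gamma_mx\}$ projects onto $M$.

Let $\Delta$ be a small open tetrahedron containing $x$, and list the following open polytopes as $Q_1,\dots,Q_r$, in this order:
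\begin{itemize}
\item $\conv(\Delta\cup s_i\Delta)$, for $i=1,\dots,n$;
\item $\conv(\Delta\cup\gamma_{i-1}\Delta\cup\gamma_i\Delta)$, for $i=1,\dots,m$;
\item $\conv(\Delta\cup\gamma_a\Delta\cup\gamma_b\Delta\cup\gamma_c\Delta)$, for all $a,b,c$.
\end{itemize}
The convex hull of four points of $\BH^3$ has surface area less than $4\pi$. So we can take $\Delta$ small enough that $S(\overline Q_j)<4\pi$ for all $j$, and that each $u\in\Delta$ is interior to $\conv\{s_1u,\dots,s_nu\}$.

Set $\Omega_j=Q_1\cup\dots\cup Q_j$. This is star-shaped about $x$, hence simply connected. The polytopes of the third kind cover $\conv\{\gamma_0x,\dots,\gamma_mx\}$, so $p(\Omega_r)=M$. The next result is where the rank enters.

\begin{prop}\label{tower}
Suppose that $j\ge n$ and that $p(\Omega_j)$ lies in a subdomain $U\subsetneq M$ with no pits. Then $p(\Omega_j)$ lies in a subdomain $U'\subset U$ with $\Per(U')\le4\pi(n-1)$.
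\end{prop}

Let us first see how this implies Theorem \ref{linear}.

\begin{proof}[Proof of Theorem \ref{linear}]
Suppose that $h(M)\vol(M)>8\pi n$. Then no set with volume $\frac12\vol(M)$ has perimeter at most $4\pi n$. Call a set \emph{small} if its volume is less than $\frac12\vol(M)$. We will use the following observation.
\begin{enumerate}
\item[$(*)$] If $U$ is a small subdomain with $\Per(U)\le4\pi(n-1)$, then each $U\cup p(Q_j)$ is a small subdomain with perimeter at most $\Per(U)+4\pi$.
\end{enumerate}
Indeed, it is a subdomain by Lemma \ref{domains}. If $B_t$ is the open ball of radius $t$ about $x$, then (P1) and the monotonicity of $S$ bound the perimeter of $U\cup p(Q_j\cap B_t)$ by $\Per(U)+4\pi\le4\pi n$. Its volume is continuous in $t$, and so never reaches $\frac12\vol(M)$.

We show by induction on $j\ge n$ that $p(\Omega_j)$ lies in a small subdomain with perimeter at most $4\pi n$. For $j=n$, apply $(*)$ a total of $n$ times, starting with the empty set. If the statement holds for some $j<r$, then Proposition \ref{hull}(2) places $p(\Omega_j)$ in a small subdomain with no pits. Proposition \ref{tower} then places it in a small subdomain with perimeter at most $4\pi(n-1)$, and $(*)$ gives the statement for $j+1$. For $j=r$ we conclude that $M$ is small, which is absurd.
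\end{proof}

We turn to Proposition \ref{tower}. Fix $j\ge n$, and define a \emph{marking} of a domain $N$ to be a lift $g:\Omega_j\to N$ such that $g(s_ix)=g(x)$ for all $i$.

\begin{lem}\label{marking}
The image of a marking is a connected subdomain with no peaks.
\end{lem}

\begin{proof}
The image is connected, and is a subdomain by Lemma \ref{domains}. Let $u\in\Delta$. By uniqueness of lifts, $g(s_iu)=g(u)$, so $g$ maps each segment $[u,s_iu]$ to a loop. Hence any path made of segments $[\gamma u,\gamma s_i^{\pm1}u]$ has a lift to $g(\Omega_j)$ that sends all their endpoints to $g(u)$. The path through $u,\gamma_1u,\dots,\gamma_iu$ is of this kind, and it lies in $\Omega_j$ once $n+i\le j$, in which case $g(\gamma_iu)=g(u)$. Thus each of $Q_1,\dots,Q_j$ is the convex hull of translates $\gamma\Delta$ on which $g(\gamma u)=g(u)$.

Now let $y$ be a point in one of these polytopes, and let $\ell$ be a height function. One of the corresponding translates contains a point $\gamma u$ no higher than $y$. Move straight from $y$ to $\gamma u$. As $\gamma u$ is interior to the convex hull of the points $\gamma s_iu$, one of them is strictly lower. Move straight to it, and repeat. The resulting path stays in $\{\ell\le\ell(y)\}$ and lifts to a path in $g(\Omega_j)$ starting at $g(y)$. It is unbounded, since it visits infinitely many points of $\Gamma u$.
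\end{proof}

\begin{proof}[Proof of Proposition \ref{tower}]
Fix a triangulation of $M$ such that $\Omega_j$ is a finite union of lifted open simplices. Under a marking, the images of two of these simplices are equal or disjoint. Define the \emph{size} of the marking to be the number of different images.

Consider all marked domains $f:N\to M$ that have no pits and satisfy $f(N)\subset U$. One example is $U$ itself, marked by $p$. Sizes are bounded, so we may choose an example $(N,g)$ of maximal size. By Lemma \ref{marking} and Proposition \ref{hull}(1), after replacing $N$ with a subdomain containing $g(\Omega_j)$ we may assume that $N$ is connected, has neither pits nor peaks, and that $\pi_1g(\Omega_j)\to\pi_1N$ is onto.

We claim that $b_1(N)\le n$. If not, some nonzero homomorphism $\pi_1N\to\BZ/2$ kills the $n$ loops $g([x,s_ix])$. The associated double cover $\hat N$ is a domain by Lemma \ref{domains}, and has no pits. As $\Omega_j$ is simply connected, $g$ lifts to a map $\hat g:\Omega_j\to\hat N$, which is a marking because those loops lift to loops. The size of $\hat g$ cannot exceed that of $g$, so the projection $\hat g(\Omega_j)\to g(\Omega_j)$ is injective. It is therefore a homeomorphism, and the double cover is trivial over $g(\Omega_j)$. This contradicts the surjectivity of $\pi_1g(\Omega_j)\to\pi_1N$.

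By Proposition \ref{area}, the subdomain $U'=f(N)$ has perimeter at most $4\pi(n-1)$.
\end{proof}

\section{Corollaries for arithmetic manifolds and covers}

Since Theorem \ref{linear} makes no assumption on injectivity radius, it applies directly to congruence arithmetic manifolds. These satisfy $\lambda_1\ge\frac34$ by Burger--Sarnak \cite{BuSa}, and hence $h\ge0.139$ by \eqref{buser}.

\begin{cor}
Every closed congruence arithmetic hyperbolic 3-manifold $M$ satisfies $\vol(M)\le181\,(\rank(\pi_1M)+4)$.
\end{cor}

For the commensurability classes of arithmetic manifolds with bounded rank, which we do not treat here, see \cite{BS} and the recent work of Zevenbergen \cite{Zev}.

The linear dependence on rank also has a consequence for finite covers.

\begin{cor}
If $M'$ is a connected cover of degree $d$ of a closed hyperbolic 3-manifold $M$, then
$$\rank(\pi_1M')\ge\frac{h(M')\vol(M)}{8\pi}\,d-4.$$
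\end{cor}

In particular, if rank grows sublinearly with degree in a tower of covers, then the Cheeger constants tend to zero. This answers a question of Biringer \cite{Biringer}, who also explains its connection, through work of Ab\'ert and Nikolov \cite{AN}, with Gaboriau's fixed price problem.

\end{document}
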